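\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Lf}{\mathsf{L}}
\newcommand{\Rt}{\mathsf{R}}

\title{Triangulations with Acute Faces in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every polyhedron, of any dimension, is shown to have a face-to-face
triangulation in which all triangles are acute. At the same time the
dihedral angles can be kept below $90^\circ+\varepsilon$, a bound that
cannot be lowered to $90^\circ$ in dimension four or higher. For the
cube the vertices are given by a formula, and the symmetries of that
formula carry the construction to all polyhedra.
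\end{abstract}

\section{Introduction}

Burago and Zalgaller proved in 1960 that every polyhedral surface can be
triangulated with acute triangles~\cite{BZ}. There are two natural ways
to ask for the same thing in higher dimensions. One may require acute
\emph{dihedral} angles, the condition behind the discrete maximum
principle~\cite{CR,BKKS}. Or one may require acute \emph{face} angles,
so that any two edges of a simplex with a common endpoint meet at less
than $90^\circ$. This weaker condition is called
$2$-well-centeredness~\cite{VHGZR}. It is the kind of acuteness used in
fast marching methods~\cite{KS}.

The dihedral problem has solutions in three dimensions. Eppstein,
Sullivan, and \"Ung\"or solved it for $\RR^3$~\cite{ESU}. VanderZee,
Hirani, Zharnitsky, and Guoy solved it for the cube and asked about
general polyhedra~\cite{VHZG}. Kopczy\'nski, Pak, and Przytycki
independently treated the Platonic solids, and they proved that the
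$d$-cube has no dihedral acute triangulation when $d\ge4$~\cite{KPP}.
Thus the dihedral form of the Burago--Zalgaller theorem fails in high
dimensions.

For face angles the literature offers examples, such as simple
three-dimensional solids~\cite{VHG} and the Coxeter triangulation
$\tilde A_d$ of $\RR^d$ (see~\cite{CKW}), together with combinatorial
obstructions~\cite{VHGZR}. We know of no earlier solution even for the
cube in all dimensions. More is known when right angles are allowed.
The cube has a triangulation by path simplices~\cite{BCER}, and Lotz
recently proved Hadwiger's conjecture that every polytope can be
dissected into path simplices~\cite{Lotz}. His dissections need not be
face-to-face, and every triangle in a path simplex is a right triangle.

This paper proves the face angle form of the Burago--Zalgaller theorem
for all polyhedra in all dimensions. The same triangulations come
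arbitrarily close to satisfying the dihedral form. The results are
stated in Sec.~\ref{sec:result}. Section~\ref{sec:construct} constructs
the triangulation of the cube, and Sec.~\ref{sec:symmetry} uses its
symmetries to pass to general polyhedra. That step needs a face-to-face
triangulation by path simplices, which is supplied in
Appendix~\ref{sec:path} by an argument that does not use~\cite{Lotz}.

\section{The Acute Triangulation}\label{sec:result}

A \emph{polyhedron} is a finite complex of convex Euclidean polytopes,
glued by isometries of faces. It need not be convex, be a manifold, or
lie in a Euclidean space. Any finite union of polytopes in $\RR^d$ can
be subdivided to give such a complex. All triangulations are
face-to-face and subdivide every given cell.

The \emph{steps} of an ordered simplex $[v_0,\dots,v_n]$ are the vectors
$e_i=v_i-v_{i-1}$, $1\le i\le n$. In a \emph{path simplex} they are
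mutually orthogonal. Put $e_0=v_0-v_n$, and call the simplex a
\emph{Selling simplex} if
\[
  \langle e_i,e_j\rangle<0\qquad(0\le i<j\le n).
\]
In lattice theory such vectors are called a strictly obtuse
superbase~\cite{CS}. A triangle is a Selling simplex exactly when it is
acute. The vectors belonging to a face are sums of the $e_i$ over
disjoint arcs of the cycle $0,\dots,n$. Hence every face of a Selling
simplex is a Selling simplex, and all of its triangles are acute.

\begin{theorem}\label{thm:main}
Let $X$ be a polyhedron of any dimension, and let $\varepsilon>0$. Then
$X$ has a triangulation, with ordered vertices, by Selling simplices
whose dihedral angles are less than $90^\circ+\varepsilon$. In
particular, every triangle of the triangulation is acute. All of its
Freudenthal refinements have the same properties, and their face angles
have a common upper bound less than $90^\circ$.
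\end{theorem}

The $N$-fold Freudenthal refinement~\cite{Fr} is a face-to-face
subdivision that cuts each ordered $n$-simplex into $N^n$ simplices. The
steps of each of them are $e_1/N,\dots,e_n/N$ in some order. So the
theorem provides arbitrarily fine, shape-regular, uniformly acute
meshes. There is also a curved version. For surfaces, with sharp angle
bounds, it is due to Colin de Verdi\`ere and Marin~\cite{CM}.

\begin{corollary}\label{cor:riem}
For every closed Riemannian manifold there is an angle $\alpha<90^\circ$
with the following property. The manifold has arbitrarily fine smooth
triangulations in which the distances between the vertices of each
triangle are the side lengths of a plane triangle with angles at most
$\alpha$.
\end{corollary}

The proof has two ingredients. The first concerns the cube $[0,1]^d$
with the inner product
\begin{equation}\label{eq:metric}
  \langle u,u'\rangle=\sum_{a=1}^d w_au_au'_a,\qquad 1/C\le w_a\le C.
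\end{equation}

\begin{proposition}\label{prop:cube}
For all $\xi>0$ that are small enough in terms of $d$ and $C$, the
construction of Sec.~\ref{sec:construct} triangulates this cube by
Selling simplices. The angles between the steps of each simplex are
$90^\circ+O(\xi)$.
\end{proposition}

For the second ingredient we allow infinite complexes. A Euclidean
simplicial complex of dimension at most $d$ is \emph{tame} if its
simplices lie, up to congruence, in a compact set of nondegenerate
simplices. A \emph{path triangulation with constant $C$} is a
triangulation in which each vertex $v$ has a \emph{rank} in
$\{0,\dots,d\}$ and a \emph{potential} $t_v\in[0,C]$, such that adjacent
vertices have different ranks and
\[
  |vv'|^2=t_{v'}-t_v\ge 1/C
\]
whenever $vv'$ is an edge and $v'$ has the larger rank. By Pythagoras'
theorem its simplices are path simplices.

\begin{proposition}\label{prop:path}
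Every tame Euclidean simplicial complex has a path triangulation, with
some finite constant.
\end{proposition}

\section{Method of Construction}\label{sec:construct}

Near the center of each $k$-dimensional face of the cube we place a
small, slightly bent grid with $k$ layers in each direction. A face thus
has one layer more than its facets. The extra layer narrows to zero
thickness at the facets, and the resulting thin wedges take up the angle
that is removed from the right angles.

\subsection*{The vertices}

Mark $d+3$ equally spaced nodes in $[0,1]$, including the endpoints.
Name them, and orient the intervals between them, as follows:
\[
  \Lf\to0\to1\to\cdots\to d\leftarrow\Rt .
\]
The nodes divide $[0,1]^d$ into small cubes, each a product of $d$
arrows. Cut each small cube into $d!$ simplices by starting with all
coordinates at the tails of their arrows and moving them to the heads
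one at a time, in every possible order. This gives the \emph{reference
triangulation}. Its vertices are the words $(n_1,\dots,n_d)$ of nodes.

Call a coordinate $a$ of a word \emph{central} if
$n_a\notin\{\Lf,\Rt\}$. The \emph{level} $k$ of the word is its number
of central coordinates. For each central coordinate put
$j_a=\min(n_a,k)$. Define
\[
  \theta=\frac1{2dC},\qquad q=1+4dC^2,\qquad \ell_j=q^j-q^{j-1},
\]
\[
  \tau=\sum_{a\ \mathrm{central}}w_a\sum_{i=1}^{j_a}\ell_i^2,\qquad
  \sigma_k(j)=\begin{cases}-2\theta&j=0,\\ -q^d&0<j<k,\\
  2\theta&j=k.\end{cases}
\]
Send the word to the point $y$ with $y_a=0$ if $n_a=\Lf$, with $y_a=1$
if $n_a=\Rt$, and otherwise with
\begin{equation}\label{eq:vertex}
  y_a=\tfrac12+\xi\,(q^{j_a}-k)+\xi^2\sigma_k(j_a)\,\tau .
\end{equation}
Extend this assignment to a map $\Psi$ that is affine on each reference
simplex. The images of the reference simplices form the desired
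triangulation. It has $\sum_k\binom dk2^{d-k}(k+1)^k$ vertices, which is
$150$ when $d=3$. In what follows, the constants in $O(\cdot)$ depend
only on $d$ and $C$.

\subsection*{The angles}

Fix a $d$-dimensional reference simplex. Let $e_a$ be the image of the
step in which coordinate $a$ moves. There are three kinds of steps.

A \emph{long} step is a move $\Lf\to0$ or $\Rt\to d$. Put $s_a=1$ in the
first case and $s_a=-1$ in the second. The step raises the level, say
from $k-1$ to $k$. Its $a$-component is $s_a/2+O(\xi)$. Its component in
a coordinate $c$ that was already central is $\xi\Delta+O(\xi^2)$, where
\begin{equation}\label{eq:delta}
  \Delta=-1\ \text{ if }n_c<k,\qquad
  \Delta=\ell_k-1\ \text{ if }n_c\ge k.
\end{equation}
Its other components vanish. At every later vertex of the simplex,
coordinate $a$ has $\sigma$-value $-2\theta s_a$.

A \emph{short} step is a move $j-1\to j$ made at a level $k\ge j$. Its
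$a$-component is $\xi\ell_j+O(\xi^2)$. Its component in any other
central coordinate $c$ is $\xi^2\sigma_k(j_c)\,w_a\ell_j^2$, and its
remaining components vanish.

A \emph{null} step is a move $j-1\to j$ made at a level $k<j$. It changes
none of the $j_c$, so $e_a=0$.

Each nonzero $e_a$ makes an angle $O(\xi)$ with the $a$th coordinate
axis. The nonzero steps are therefore independent and nearly orthogonal,
and they are the steps of the image simplex. We show that
$\langle e_a,e_b\rangle<0$ for any two of them, where $a$ moves before
$b$.

\begin{enumerate}
\item \emph{Both are long.} Then
$\langle e_a,e_b\rangle=\frac12\xi w_as_a\Delta+O(\xi^2)$. If $s_a=1$,
then $n_a=0$ and $\Delta=-1$. If $s_a=-1$, then $n_a=d$ and
$\Delta\ge1$. Either way $s_a\Delta\le-1$.

\item \emph{Step $a$ is short, ending at node $j$, and $b$ is long.}
The level is at least $j$ before $b$ moves, so $\Delta=-1$ and
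\[
  \langle e_a,e_b\rangle=-\xi^2w_a\ell_j+O(\xi^3).
\]

\item \emph{Step $a$ is long, and $b$ is short, ending at node $j$.}
The $a$- and $b$-components give
\[
  \langle e_a,e_b\rangle=\xi^2w_b\ell_j(\Delta-\theta w_a\ell_j)
  +O(\xi^3).
\]
While $a$ moves we have $n_b=j-1$, so \eqref{eq:delta} gives
$-1\le\Delta<q^{j-1}$. On the other hand
$\theta w_a\ell_j\ge2q^{j-1}$.

\item \emph{Both are short.} Say that $a$ ends at node $i$ at level $k$,
and $b$ ends at node $j$ at level $k'\ge k$. Then
\[
  \langle e_a,e_b\rangle=\xi^3w_aw_b\ell_i\ell_j
  \bigl[\sigma_{k'}(i)\,\ell_j+\sigma_k(\min(j-1,k))\,\ell_i\bigr]
  +O(\xi^4).
\]
If either $\sigma$-value is $-q^d$, the bracket is negative, because
$2\theta\ell_d<q^d$. Otherwise $i=k'$. Since $i\le k\le k'$, this forces
$i=k=k'$. Then $j-1<k$, which forces $j=1$. Both $a$ and $b$ are
central, so $k\ge2$, and the bracket is $2\theta(\ell_1-\ell_k)<0$.
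\end{enumerate}

It remains to consider $e_0=-\sum_be_b$. For a long step,
$-\langle e_a,e_0\rangle=w_a/4+O(\xi)>0$. For a short step ending at
node $j$, cases 2--4 and the bound $\theta\sum_bw_b\le\frac12$ give
\[
  -\langle e_a,e_0\rangle\ge
  \xi^2w_a\ell_j\bigl(\tfrac12\ell_j-d\bigr)+O(\xi^3)>0,
\]
since $\ell_j\ge4d$. So for small $\xi$ every image simplex is a Selling
simplex.

\subsection*{The simplices fit together}

Let $0<\zeta\ll\xi$, and define $\Psi_\zeta$ by adding $\zeta n_a$ to
\eqref{eq:vertex}. Each null step becomes $\zeta$ times a coordinate
vector. Every step now has nearly the direction of its reference step,
so $\Psi_\zeta$ has positive Jacobian on every simplex. The same holds
within each face of the cube, and each open face is mapped into itself.
On each open face, therefore, $\Psi_\zeta$ is an open,
orientation-preserving map of degree one, and so it is bijective. Hence
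$\Psi_\zeta$ is a homeomorphism of the cube.

It follows that $\Psi$ is onto and has connected fibers. Indeed, suppose
$|\Psi_\zeta-\Psi|\le\eta$, and let $B_\eta$ be the set of points of the
cube within distance $\eta$ of $y$. Then
\[
 \Psi^{-1}(y)\subset\Psi_\zeta^{-1}(B_\eta)\subset\Psi^{-1}(B_{2\eta}).
\]
The middle set is connected, and the last set shrinks to the fiber as
$\eta\to0$.

To each $p\in\Psi^{-1}(y)$ assign the image of the smallest reference
simplex containing $p$. For any reference simplex $\omega$ containing
$p$, this is the face of $\Psi(\omega)$ that has $y$ in its relative
interior. So the assignment is constant on the part of the fiber in
$\omega$, and by connectedness it is constant on the whole fiber. Each
point of the cube thus lies in the relative interior of exactly one
image simplex. This proves Proposition~\ref{prop:cube}.

\section{Symmetries of the Triangulation}\label{sec:symmetry}

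Formula~\eqref{eq:vertex} treats all coordinates alike, and the weights
enter it only through the sum $\tau$. These two facts allow copies of
the triangulation to be assembled.

Let $O=\{1\ge y_1\ge\dots\ge y_d\ge0\}$. This is a path simplex with
vertices $p_0,\dots,p_d$, where $p_i$ has $i$ leading ones. No reference
simplex crosses a hyperplane $y_a=y_b$, so each face of $O$ is a
subcomplex of the reference triangulation. For small $\xi$,
formula~\eqref{eq:vertex} preserves the relations $y_a\ge y_b$,
$y_a=y_b$, $y_a=0$, and $y_a=1$. Thus $\Psi$ maps every face of $O$ into
itself, and consequently onto itself. The new triangulation therefore
restricts to a triangulation of each face of $O$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d=\dim X$. Triangulate $X$ in any way, and apply
Proposition~\ref{prop:path}. Consider a simplex $\omega$ of the
resulting path triangulation, with ranks $i_0<\dots<i_n$ and potentials
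$t_0<\dots<t_n$. Put
\[
  w_a=\frac{t_m-t_{m-1}}{i_m-i_{m-1}}\quad\text{for }i_{m-1}<a\le i_m,
\]
and put $w_a=1$ for all other $a$. In the metric~\eqref{eq:metric}, the
face $[p_{i_0},\dots,p_{i_n}]$ of $O$ is isometric to $\omega$. Transfer
its triangulation to $\omega$, using the same $C$ and $\xi$ for all
$\omega$.

On this face the coordinates $a\le i_0$ and $a>i_n$ are not central, and
$n_a$ is constant on each block $i_{m-1}<a\le i_m$. So $\tau$ depends on
the weights only through the block sums $t_m-t_{m-1}$. The weights
chosen for any simplex containing $\omega$ have these same block sums.
Hence the triangulations agree on common faces. Order the vertices
lexicographically by $(k,\sum_aj_a)$, breaking ties arbitrarily. This
pair increases along each nonzero step, so all simplices are Selling
simplices in this order.

The steps of each simplex are within $O(\xi)$ of being orthogonal. A
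linear map with distortion $1+O(\xi)$ therefore carries it to a path
simplex. Such a map changes dihedral angles by $O(\xi)$, and path
simplices are nonobtuse. So the dihedral angles are less than
$90^\circ+\varepsilon$ for small $\xi$.

Both the Selling property and the near orthogonality survive a
permutation of the steps. They therefore hold in every Freudenthal
refinement. Only finitely many shapes occur in these refinements, which
gives the uniform bound on the face angles.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:riem}]
The proof above applies to any tame complex. Since the weights range
over a compact set, it gives a tame triangulation with face angles
bounded away from $90^\circ$. Take a smooth triangulation of the
manifold~\cite{Wh}. Give each edge of its $N$-fold Freudenthal
refinement $N$ times its Riemannian length. The disjoint union of these
complexes, over all large $N$, is a tame Euclidean complex. Triangulate
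it as above. As $N\to\infty$, the Euclidean length of each new edge is
$(1+o(1))N$ times the Riemannian distance between its endpoints,
uniformly over the edges.
\end{proof}

\section{Conclusions}

The theorem of Burago and Zalgaller holds in every dimension when it is
read as a statement about triangles. Moreover, the obstruction to acute
dihedral angles found in~\cite{KPP} disappears once an arbitrarily small
excess over $90^\circ$ is allowed, even if all face angles must be
strictly acute.

Some things are not proved here. The tetrahedra produced in $\RR^3$ need
not be dihedral acute, so Theorem~\ref{thm:main} does not answer the
dihedral question of~\cite{VHZG}. Every triangle contains its
circumcenter, but simplices of higher dimension need not. Does every
polyhedron, or even the $d$-cube for every $d$, have a triangulation in
which all simplices of all dimensions contain their circumcenters in
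their interiors? It would also be useful to know how far below
$90^\circ$ the face angles of a triangulated $d$-cube can be kept, since
the margin given by~\eqref{eq:vertex} is very small.

\appendix
\section{Path Triangulations}\label{sec:path}

We prove Proposition~\ref{prop:path} by induction on the dimension $d$.
The case $d=0$ is trivial. Let $X$ be a tame complex of dimension $d$,
and assume the proposition in lower dimensions. Infinite complexes are
allowed so that, by applying the hypothesis to a disjoint union, we
obtain one constant for a whole family.

The plan is to remove small balls around the vertices of $X$ and to cut
the rest into pieces that are nearly products. The pieces are meshed
separately, and thin layers reconcile their meshes.

\subsection{Centers and meshes}

The first lemma turns an approximate path triangulation into an exact
one. It uses the familiar subdivision at weighted circumcenters
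(see~\cite{BCER,Gl}).

\begin{lemma}\label{lem:center}
For each $C\ge2$ there is $\varepsilon_C>0$, depending only on $C$ and
$d$, with the following property. Let $D\ge C$. Suppose that a
simplicial complex of dimension at most $d$ has edge lengths and vertex
values $t_v\in[0,C]\cup[D,D+C]$ such that on every edge
\[
  |t_v-t_{v'}|\ge1/C,\qquad
  \bigl|\,|vv'|^2-|t_v-t_{v'}|\,\bigr|\le\varepsilon_C .
\]
Then the lengths define Euclidean simplices. There are interior points
$c_\sigma\in\sigma$ and numbers $t_\sigma\ge0$ such that, for
$\sigma\subset\omega$, the point $c_\omega$ projects orthogonally to
$c_\sigma$ and $|c_\omega-c_\sigma|^2=t_\omega-t_\sigma$. The barycentric
subdivision at these points is a path triangulation whose constant
depends only on $C$, $D$, and $d$.
\end{lemma}

\begin{proof}
Define $\Phi$ by $\Phi(0)=0$ and $\Phi'(0)=\frac12$, with
$\Phi''=-1/(2C)$ on the two intervals and $\Phi''=0$ between them. Order
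a simplex $\sigma=[v_0,\dots,v_n]$ by its values $t_0<\dots<t_n$. The
Gram matrix of its steps differs from
$\operatorname{diag}(t_a-t_{a-1})$ by at most $2\varepsilon_C$ in each
entry, so it is positive definite.

Let $c_\sigma=v_0+\sum y_ae_a$ be the point at which
$|c_\sigma-v_i|^2+\Phi(t_i)$ is independent of $i$, and let $t_\sigma$ be
the common value. Subtracting consecutive equations gives
\[
  y_a=\frac12+\frac{\Phi(t_a)-\Phi(t_{a-1})}{2(t_a-t_{a-1})}
  +O(\varepsilon_C),
\]
with an implied constant that depends only on $C$ and $d$. The chord
slopes of $\Phi$ lie in $[-\frac12,\frac12]$. Consecutive slopes drop by
at least $1/(4C^2)$, because $\Phi''=-1/(2C)$ on an interval of length
$1/C$ on at least one side of $t_a$. So $1>y_1>\dots>y_n>0$ with uniform
gaps, and the barycentric coordinates of $c_\sigma$ are bounded below.
The equations for $c_\omega$ include those for $c_\sigma$, which gives
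the statement about projections. The distance formula follows from
Pythagoras' theorem. Give $c_\sigma$ the rank $\dim\sigma$.
\end{proof}

The next lemma shows that small changes to a triangulation leave it a
triangulation.

\begin{lemma}\label{lem:homeo}
Let $\phi$ be a continuous map of a convex polytope that takes each face
into itself. Suppose the polytope is a finite union of closed sets, on
each of which $\phi-\mathrm{id}$ is locally $\frac12$-Lipschitz. Then
$\phi$ is a homeomorphism.
\end{lemma}

\begin{proof}
The map $\phi-\mathrm{id}$ is $\frac12$-Lipschitz along every segment,
so $\phi$ is injective. It preserves faces, so it has degree one and is
onto.
\end{proof}

We also need complexes whose cells are affine copies of finitely many
model polytopes. A Riemannian metric on such a complex, agreeing on
common faces, is \emph{tame} if in model coordinates it is bounded,
uniformly continuous, and uniformly positive definite, with the same
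bounds on all cells. A cellwise $C^1$ embedding is \emph{tame} if its
derivative is likewise bounded, uniformly continuous, and uniformly
injective, and the preimage of each cell is a finite subcomplex. All
estimates below are uniform over cells.

Let $\Omega$ be a closed subset of a complex with a tame metric $g$. A
\emph{mesh family} on $\Omega$ with constant $C$ consists, for every
small $\delta>0$, of a simplicial complex $T$, a homeomorphism
$\psi:T\to\Omega$, and vertex potentials in $[0,C]$ that differ by at
least $1/C$ along edges. We require that the preimage of each cell be a
finite subcomplex. We also require that on each simplex $\psi$ be $C^1$,
with $D\psi$ varying by only $o(\delta)$. Let $|vv'|$ be the $g$-length
of the image of an edge, divided by $\delta$. The \emph{error} of the
family is
\[
  \limsup_{\delta\to0}\ \sup_{vv'}\
  \bigl|\,|vv'|^2-|t_v-t_{v'}|\,\bigr| .
\]
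Call $\Omega$ \emph{good} if it has a mesh family with error zero. Mesh
families can be transported by tame embeddings, and they have four
further properties.

\begin{enumerate}
\item[(a)] \emph{A family with error less than $\varepsilon_C$ can be
subdivided to one with error zero.} The Euclidean metric defined by the
lengths $|vv'|$ differs from $\delta^{-2}\psi^*g$ by $o(1)$, so we may
apply Lemma~\ref{lem:center}. We call this \emph{centering}. It works
equally for potentials in $[0,C]\cup[D,D+C]$, with $D$ independent of
$\delta$.

\item[(b)] \emph{If $\Omega$ is good for $g$, it is good for any tame
metric $\lambda g$.} Replace $t_v$ by $\lambda(\psi(v))t_v$.

\item[(c)] \emph{Metric products of good sets are good, with a constant
depending only on those of the factors.} Order simplices by potential,
use the staircase triangulation of each product of simplices, and add
the potentials.

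\item[(d)] \emph{Every complex of dimension less than $d$ with a tame
metric is good.} Take the $\lceil1/\delta\rceil$-fold Freudenthal
refinement of its barycentric subdivision, with the lengths $|vv'|$. The
disjoint union over small $\delta$ is a tame Euclidean complex, and the
induction hypothesis applies to it.
\end{enumerate}

\subsection{Joining two meshes}

Replace $X$ by its barycentric subdivision. Its vertices then have ranks
in $\{0,\dots,d\}$ that are distinct on each simplex. Let $f_0$ be the
piecewise affine extension of the rank, and put
$\Sigma_k=f_0^{-1}(k+\frac12)$. A \emph{cylinder} is a tame embedding of
$\Sigma_k\times I$ in $X$, where $I$ is a compact interval, under which
each simplex $\omega$ has preimage $(\Sigma_k\cap\omega)\times I$. The
cylinder is \emph{orthogonal} for a tame metric $g$ if $g$ pulls back to
$g_z+dz^2$, where $z\in I$ and $g_z$ is a metric on $\Sigma_k$.

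\begin{lemma}\label{lem:join}
Suppose that $\Omega\subset X$ contains an orthogonal cylinder
$\Sigma\times[-c,c]$ whose middle level cuts $\Omega$ into two good sets
$\Omega_-$ and $\Omega_+$. Then $\Omega$ is good. Also, every orthogonal
cylinder is good.
\end{lemma}

The layer of joins in the proof is modeled on Edelsbrunner's
decomposition of a union of balls~\cite{Ed}.

\begin{proof}
Let $R$ be a large number, to be chosen later, and let $\delta$ be small
in terms of $R$. All constants are independent of $R$ and $\delta$.

\emph{Opening a gap.} Push the two meshes away from $z=0$ by
$(R+3)\delta$, using a fixed smooth cutoff in $z$. Their errors remain
zero. Attach two product layers of thickness $\delta$ to each exposed
boundary, adding $1$ to the potential across each layer. Across the
first layer, interpolate linearly from the curved triangulation of
$\Sigma$ to the straight one with the same vertices. These differ by
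$o(\delta)$ in $C^1$ on each simplex, so Lemma~\ref{lem:homeo} applies at
every height. Make the second layer piecewise affine.

Write each vertex on the free side of the second layer as a convex
combination of the vertices of the smallest cell of $\Sigma$ containing
it. Round the coefficients to multiples of $1/(M\lceil1/\delta\rceil)$,
keeping their sum equal to one. For a large constant $M$ the result is
still a triangulation, by Lemma~\ref{lem:homeo}, and its error is small
enough for centering. Call the rounded triangulations of $\Sigma$ on the
two sides $K_-$ and $K_+$. Now center both meshes. Their free boundaries
become the barycentric subdivisions of $K_\pm$, with vertices $c_\sigma$
and potentials $t_\sigma$.

\emph{A common subdivision.} Multiply the barycentric coordinates of $X$
by $2\,d!\,M\lceil1/\delta\rceil$. The simplices of $K_\pm$ then have
integer vertices and bounded diameter. So their pairwise intersections
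take only finitely many shapes up to translation. The barycentric
subdivision of the complex of intersections is therefore tame, uniformly
in $R$ and $\delta$, when lengths are measured in units of $\delta$. Its
dimension is less than $d$. By induction it has a path triangulation
$L$, with potential $t^L$ and a uniform constant.

\emph{Filling the gap.} In units of $\delta$ the gap is
$\Sigma\times[-R-1,R+1]$. We describe its upper half, using $K=K_+$; the
lower half is treated in the same way. Triangulate $L\times[0,1]$ as a
product. Then, for each simplex $\sigma$ of $K$ in order of increasing
dimension, fill $\sigma\times[1,R+1]$ by coning its bottom and sides to
the point $(c_\sigma,R+1)$. On top this induces the barycentric
subdivision of $K$, as required. Give $(v,0)$ the potential $t^L_v$ and
$(v,1)$ the potential $t^L_v+1$. Add $R^2+1$ to all potentials in the two
outer meshes.

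For a vertex $v$ of $L$, let $\sigma(v)$ be the smallest simplex of $K$
containing it, and put $p(v)=|v-c_{\sigma(v)}|^2-t_{\sigma(v)}$. By
Lemma~\ref{lem:center},
\[
 |v-c_\sigma|^2=p(v)+t_\sigma\qquad\text{whenever }v\in\sigma .
\]
Raise the vertex $(v,1)$ by $\alpha(v)=(p(v)+t^L_v)/(2R)$. The
piecewise affine extension of this displacement has gradient $O(1/R)$,
so we still have a triangulation. The edge from the raised vertex to
$(c_\sigma,R+1)$ has squared length
\[
  p(v)+t_\sigma+(R-\alpha(v))^2+o(1)
  =R^2+t_\sigma-t^L_v+\alpha(v)^2+o(1).
\]
This is the difference of the potentials, up to $O(1/R^2)+o(1)$. Every
other edge has error $O(1/R)+o(1)$. The potentials lie in
$[0,C]\cup[D,D+C]$, where $D=R^2+1$ and $C$ is independent of $R$. We may
thus fix $R$ so large that centering applies. Hence $\Omega$ is good.

For the last assertion, apply (d) to the disjoint union of the complexes
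$(\Sigma,g_z)$, $z\in I$. Mesh intervals uniformly, with potentials
alternating between $0$ and $1$. By (c), (a), and uniform continuity,
every sufficiently short section of the cylinder is good. Join finitely
many such sections by the first assertion.
\end{proof}

\subsection{A plane corner}

Fix a smoothed minimum $\mu(x,y)$ for $x,y\ge0$. It is to be smooth for
$x,y>0$, symmetric, homogeneous of degree one, nondecreasing in each
variable, and equal to $\min(x,y)$ unless $\frac12<x/y<2$. Put
\[
  H=\{(x,y):|x|\le2,\ 0\le y\le2,\ \mu(|x|,y)\le1\}.
\]
This is a T-shaped junction with rounded inner corners. Its three ends
are $\{\pm2\}\times[0,1]$ and $[-1,1]\times\{2\}$.

\begin{lemma}\label{lem:corner}
The region $H$ is good.
\end{lemma}

\begin{proof}
It consists of four reflected copies of $Q=H\cap\{0\le y\le x\}$, which
has one curved side and angles $45^\circ,90^\circ,90^\circ,90^\circ$.
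Replace the curved side by a fine inscribed path. Bishop proved that a
polygon with all angles at least $30^\circ$ has a triangulation with all
angles in $[30^\circ,75^\circ]$~\cite{Bi}. Take such a triangulation,
move its vertices by the radial map of the polygon onto $Q$, and bend
the boundary edges onto the curve. If the inscribed path is fine enough,
each triangle is moved by a smooth map with derivative as close to the
identity as we wish. The fine Freudenthal refinements then consist of
uniformly acute triangles. Subdivide them barycentrically at the
circumcenters determined by the lengths $|vv'|$, with squared
circumradii as potentials. This gives a family with error zero on $Q$,
and by reflection on $H$.
\end{proof}

\subsection{Cutting the complex into good pieces}

Now let $g$ be the Euclidean metric of $X$. Call a function
\emph{adapted} if it is smooth on each closed simplex, where it is
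defined, and its gradient at each point is tangent to every face
containing that point. Smooth functions of adapted functions are
adapted, and their gradient flows preserve all faces.

Everything below is defined simplex by simplex, with constants shared by
all simplices. It depends continuously, together with its derivatives,
on the edge lengths. These range over a compact set, so the resulting
metrics and embeddings are tame.

\emph{A height function.} Let $r$ be the distance to the nearest vertex.
Choose $\rho>0$ so small that, in each simplex, the ball of radius
$10\rho$ about a vertex $v$ misses the opposite facet and has
$|f_0-f_0(v)|<\frac1{10}$. Let $m\le r$ be a smooth nondecreasing
function of $r$ that equals $r$ for $r\le4\rho$ and is constant for
$r\ge5\rho$.

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. Choose $1=\eta_0\gg\eta_1\gg\dots\gg\eta_d>0$. Within a
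simplex, let $s_j$ be the distance to its $j$-skeleton, and let $\pi_j$
be the nearest point map. Away from the vertices put
\[
  \chi_j=\chi\Bigl(\frac{s_j}{\eta_jm}\Bigr),\qquad
  f=\sum_{j=1}^d\chi_j\prod_{1\le i<j}(1-\chi_i)\cdot f_0\circ\pi_j .
\]
The coefficients sum to one. The $j$th term matters only where
$s_j\le2\eta_jm$ and $s_{j-1}\ge\eta_{j-1}m$. Such a point has a unique
nearest $j$-face and projects to its interior. Moreover, every face
containing the point contains this $j$-face. It follows that $f$ is
adapted and that its definitions agree on common faces. Within $4\rho$
of a vertex of rank $k$ we have $f=k+ru$, where $u$ is a function on the
spherical link of the vertex.

To compare $f$ with $f_0$, let $\lambda_i$ be the barycentric coordinate
of the vertex of rank $i$. Let $V$ be the vector field
$\dot\lambda_i=(i-f_0)\lambda_i$ where $r\ge5\rho$. Within $4\rho$ of a
vertex of rank $k$, let it be $\dot\lambda_i=(i-k)\lambda_i$ for
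$i\ne k$. Interpolate by a cutoff in $r$. This field is tangent to all
faces, and $Vf_0\ge cm$ for some $c>0$. Also $|V|=O(m)$, and
$Vs_j=O(s_j)$ wherever the $j$th term matters. Hence
\[
  f-f_0=O(\eta_1m),\qquad V(f-f_0)=O(\eta_1m),
\]
with constants independent of the $\eta_j$. For small $\eta_1$ the
functions $f_s=f_0+s(f-f_0)$, $0\le s\le1$, therefore satisfy
$Vf_s\ge cm/2$. In particular $\nabla f\ne0$.

Following Moser~\cite{Mo}, flow for unit time along
$-(f-f_0)V/(Vf_s)$. The resulting map preserves faces, carries the
levels of $f_0$ to those of $f$, and commutes with dilations within
$3\rho$ of each vertex.

Let $\Omega=\{r\ge\rho\}$, and fix a rank $k$. Put
$S=\Omega\cap\{f=k\}$. Let $P$ be the union of the spheres $r=\rho$ about
the vertices of rank $k$. Let $P^\pm$ be its parts where $\pm u\ge0$, and
let $E=S\cap P$. Pull these sets back by the flow, and then adjust
radially so that the spheres become flat truncations of the simplices.
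This shows that $S\cup P$ is a tame image of a complex of dimension less
than $d$, in which $S$, $P^\pm$, and $E$ are subcomplexes. Likewise
$\{f=k+\frac12\}$ is a tame image of $\Sigma_k$.

\emph{Coordinates near $E$.} In the link, $\nabla u$ is nonzero along
$\{u=0\}$ and tangent to the faces. The faces are totally geodesic, so
the signed distance to $\{u=0\}$ is adapted near that set. Using a
cutoff, extend it to an adapted function $\tilde u$ with the same sign
as $u$. Choose $\beta>0$ with $\beta|\tilde u|\le\rho|u|$.

On $\Omega\cap\{|f-k|\le\frac12\}$ define $x$ and $y$ as follows. Where
$r\ge2\rho$, put $x=f-k$ and $y=\infty$. Where $r<2\rho$, put
\[
  x=(1-\kappa(r))\,\beta\tilde u+\kappa(r)\,ru .
\]
Here $\kappa$ is smooth and nondecreasing, vanishes exactly for
$r\le\rho+\gamma$, and equals $1$ near $2\rho$; the number $\gamma>0$ is
small. Let $y$ be a function of $r$ with positive derivative that equals
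$\beta\log(r/\rho)$ for $r\le\frac32\rho$ and tends to infinity as
$r\to2\rho$. Then $S=\{x=0\}$, $P=\{y=0\}$, and $\nabla x\ne0$ on $S$.
Near $E$ the gradients of $x$ and $y$ are orthogonal, and both have
length $\beta/r$.

Put $F_k=\mu(|x|,y)$. Where it is positive this function is adapted, and
it has no critical points there. For $r\ge2\rho$ this holds because
$F_k=|f-k|$. For $r<2\rho$ we have $\partial_r|x|\ge0$ and
$\partial_ry>0$, so $\partial_rF_k>0$ unless $\kappa=0$ and
$\partial_y\mu=0$. In that case $|x|<2y$ and $r\le\rho+\gamma$. For small
$\gamma$ the point is then near $E$, and $\nabla F_k$ is a nonzero
multiple of $\nabla x$.

\emph{The junctions.} We claim that $G_k=\{F_k\le h\}$ is good for small
$h>0$. Consider the fields $A=\nabla x/|\nabla x|^2$ near $S$ and
$B=\nabla y/|\nabla y|^2$ near $P$. Cut them off away from these sets,
and write $A^a$ and $B^b$ for their flows. Near $E$ they commute, $A$
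preserves $y$, and $B$ preserves $x$. Glue $S\times[-h,h]$ and
$P^\pm\times[0,h]$ to the three ends of $E\times hH$. The maps
\[
  (e,a,b)\mapsto A^aB^be,\qquad
  (s,a)\mapsto A^aB^{2h}s,\qquad
  (p,b)\mapsto B^bA^{\pm2h}p,
\]
for $e\in E$, $s\in S$, and $p\in P^\pm$, together parametrize $G_k$ by
this union.

Choose a tame metric $\lambda g$ with $\lambda=|\nabla x|^2$ on $S$ and
$\lambda=|\nabla y|^2$ on $P$. These values agree on $E$. In this metric
$A$ is a unit normal to $S$ and $B$ is a unit normal to $P$. So as
$h\to0$, the ratio of the pulled back metric to the product metric on
each part tends uniformly to one.

By (d), $S\cup P$ has a mesh family with error zero for $\lambda g$. By
Lemma~\ref{lem:corner} and scaling, $hH$ has one whose constant is
independent of $h$. Use its restrictions to the ends as the meshes of
the interval factors. The product meshes then agree where the parts are
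glued, and their constant is independent of $h$. For small $h$ their
error on $G_k$ is small enough for centering. With (b), this proves the
claim.

\emph{The cylinders.} Where $k<f<k+1$, put $z=k+F_k$ if
$f\le k+\frac12$, and $z=k+1-F_{k+1}$ otherwise. Near $f=k+\frac12$ both
expressions equal $f$. The flow of $\nabla z/|\nabla z|^2$ identifies
$\{k+h/2\le z\le k+1-h/2\}$ with a cylinder over $\Sigma_k$, which is
orthogonal for $|\nabla z|^2g$. These cylinders are disjoint, so one tame
metric conformal to $g$ makes all of them orthogonal. The set $\Omega$
is the union of $G_0,\dots,G_d$ and the sections
$\{k+h\le z\le k+1-h\}$. By Lemma~\ref{lem:join} and (b), $\Omega$ is
good for $g$.

\subsection{Filling the balls}

Take a mesh family on $\Omega$ with error zero. The spheres $r=\rho$ are
subcomplexes. Move each mesh vertex $v$ on these spheres radially to
distance $(\rho^2-\delta^2t_v)^{1/2}$ from the center, a displacement of
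$O(\delta^2)$. Replace each curved simplex by the straight simplex with
the resulting vertices. This defines a map $\phi$ on $\Omega$, which we
extend over each ball by coning from its center. The local Lipschitz
constant of $\phi-\mathrm{id}$ is $o(1)$ on every piece. By
Lemma~\ref{lem:homeo}, the straight simplices and the cones triangulate
$X$ when $\delta$ is small.

Give the centers of the balls the potential $D=\rho^2/\delta^2$. In
units of $\delta$, an edge from a center to $v$ has squared length
exactly $D-t_v$. All other edges have error $o(1)$. Since
$\varepsilon_C$ does not depend on $D$, we may fix one small $\delta$ for
which Lemma~\ref{lem:center} applies. It gives a path triangulation of
$X$, which completes the induction and proves
Proposition~\ref{prop:path}. \qed

\end{document}
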